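# The Nash problem for threefolds, and for surfaces in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the irreducible components of the space of arcs through the singular locus of every normal complex threefold. They are read off from discrepancies on the canonical model. We also prove that the Nash map is bijective for surfaces over an algebraically closed field of any characteristic, and we answer the revised Nash problem of Johnson and Kollár in the negative. The main tool is an inequality valid in every dimension and characteristic: a proper generization of an arc lowers its log discrepancy, measured on a minimal model, by at least one.

## 1. Introduction

Let $X$ be a variety over an algebraically closed field $k$. Write $X_\infty$ for its arc space and $X_\infty^Z$ for the set of arcs centered in a closed subset $Z$. A prime divisor $E$ over $X$ determines an irreducible closed set $N_E\subset X_\infty$, the closure of the images of the arcs meeting $E$ transversally at a general point.

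The divisor $E$ is **Nash** if $N_E$ is an irreducible component of $X_\infty^{\operatorname{Sing}X}$. It is **essential** if its center on every resolution is an irreducible component of the preimage of $\operatorname{Sing}X$.

If $X$ has a resolution, every component of $X_\infty^{\operatorname{Sing}X}$ not contained in $(\operatorname{Sing}X)_\infty$ equals $N_E$ for an essential divisor $E$ [Na, IK]. In characteristic zero, and for isolated singularities, there are no other components. The resulting injection is the *Nash map*. Nash asked whether it is surjective, and the Nash problem in its present form is to determine its image.

### Previous results

Plénat and Popescu-Pampu [PP] gave a criterion for surjectivity in terms of ample divisors on a resolution. Surjectivity holds for toric varieties [IK]. It fails in general in dimension at least four [IK] and in dimension three [dF, JK].

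*Surfaces.* In characteristic zero, Fernández de Bobadilla and Pe Pereira [FP] proved that the Nash map is bijective. In positive characteristic the problem has remained open. It was known for special classes, including minimal and toric singularities, and de Fernex and Wang [dFW2] recently settled rational double points. The characteristic zero proofs do not extend, because of wild ramification and the failure of wedge lifting [Re, dFW2].

*Higher dimensions.* The strongest general result is due to de Fernex and Docampo [dFD]. In characteristic zero, the exceptional divisors on a minimal model over $X$, called *terminal valuations*, are Nash. This contains the characteristic zero case of the theorem of [LR] on non-uniruled divisors.

Not all Nash divisors are terminal, and even for threefolds complete answers were available only for special classes. Among the classes treated are $cA$ points [JK], $cA/r$ points [Ch], isolated compound Du Val points [dFW1], and varieties with certain torus actions [IK, BLM]. Lin [Li] conjectured that divisors of minimal discrepancy over a terminal threefold point are Nash, and proved this for type $cAx/2$. Johnson and Kollár proposed a general answer in dimension three in terms of *very essential* divisors ([Ko1, Problem 16], [JK, §5]).

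### New results

For a normal variety $Y$ with $K_Y$ $\mathbb Q$-Cartier, let $A_Y(E)$ be the log discrepancy of $E$, that is, the discrepancy plus one. Let $c_Y(E)$ be the center of $E$, a closed subvariety. The variety $Y$ is *canonical* if $A_Y(E)\ge1$ for all $E$.

The *canonical model* of $X$ is a projective birational morphism $W\to X$ such that $W$ is canonical and $K_W$ is ample over $X$. It exists and is unique in characteristic zero [Ko2, Theorem 1.31].

**Theorem A.** *Let $X$ be a normal complex threefold with canonical model $W$. A divisor $E$ centered in $\operatorname{Sing}X$ is Nash if and only if one of the following holds:*

1. *$A_W(E)<2$;*
2. *$A_W(E)=2$, and $c_W(E)\not\subset c_W(T)$ for every divisor $T$ centered in $\operatorname{Sing}X$ with $A_W(T)=1$.*

The divisors $T$ in (2) are exactly the terminal valuations. In particular, *the Nash divisors of a terminal threefold are exactly the divisors of discrepancy at most $1$ over its singular points.* This proves Lin's conjecture.

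**Theorem B.** *The Nash map is bijective for every surface over an algebraically closed field of any characteristic.*

Both theorems rest on the following inequality, whose proof does not use resolution of singularities. Let $\alpha_E$ be the generic point of $N_E$. Write $\beta\succ\alpha$ if $\alpha$ lies in the closure of $\beta$ and $\alpha\neq\beta$.

**Theorem C.** *Let $Y\to X$ be a projective birational morphism of varieties, in any dimension and characteristic, with $Y$ canonical and $K_Y$ nef over $X$. Let $E$ be a divisor over $X$. Let $\beta\succ\alpha_E$ be an arc on $X$ centered in a proper closed subset. Then $\operatorname{ord}_\beta=q\operatorname{ord}_F$ for a divisor $F$ over $X$ and an integer $q\ge 1$, and*
$$q\,A_Y(F)\le A_Y(E)-1.$$
*If $K_Y$ is ample over $X$ and equality holds, then $c_Y(E)\subset c_Y(F)$.*

Thus every divisor centered in $\operatorname{Sing}X$ with $A_Y(E)<2$ is Nash. The theorem of [dFD] is the case $A_Y(E)=1$ in characteristic zero.

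**Theorem D.** *There is a normal complex threefold with an isolated singularity and a very essential divisor that is not Nash.*

### Method and sources

Studying specializations through one-parameter families of arcs goes back to Lejeune-Jalabert [LJ]. The criterion of [PP] compares the orders of an ample divisor along two arcs. We compare the order along the special arc with the sum of the orders at all points of the nearby disc. These extra points are the *returns* of Pe Pereira [Pe, FP]. As in [dFD], the relevant divisor is the nef canonical divisor of a minimal model.

The new step is a count of transcendence degrees by Hermite interpolation at the returns. It replaces the Euler characteristic and ramification estimates of [FP, dFD]. Division by a Weierstrass polynomial is borrowed from Drinfeld [Dr].

For the converse in dimension three we count jet equations, in the spirit of [Mu, dFW1], on the spaces of fractional arcs introduced in [DL2].

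## 2. Preliminaries

An *arc* is a point $\gamma$ of the scheme $X_\infty$. It is represented by a morphism $\operatorname{Spec}K[[t]]\to X$, where $K$ is any extension of the residue field $k(\gamma)$. If $X$ is affine, $k(\gamma)$ is generated by the coefficients of the series $\gamma^*g$ for $g\in\mathcal O(X)$. The center $c_X(\gamma)$ is the closure of the image of the closed point.

An arc is *fat* if the morphism representing it is dominant. A fat arc defines a valuation $\operatorname{ord}_\gamma$ of $k(X)$ and lifts uniquely to every proper birational model. It therefore has an order along every $\mathbb Q$-Cartier divisor on such a model.

If $\beta\succ\alpha$, then $c_X(\beta)\supset c_X(\alpha)$, and $\beta$ is fat whenever $\alpha$ is. An arc $\alpha$ is *maximal* in a closed set if the set contains no $\beta\succ\alpha$. The maximal arcs are the generic points of the irreducible components. Maximality can be checked after replacing $X$ by an open set meeting the center.

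A divisor $E$ over $X$ can be realized as a smooth divisor on a smooth variety $U$ with a birational morphism $U\to X$, not necessarily proper. Then $\alpha_E$ is the image of the generic point of $U_\infty^E$. It is fat, and $\operatorname{ord}_{\alpha_E}=\operatorname{ord}_E$.

**Lemma 2.1.**

(a) *Let $L\subset K$ be fields. If $z\in K((t))$ is algebraic over $L((t))$, then its coefficients are algebraic over $L$.*

(b) *Let $\rho$ be a morphism of schemes and let $\beta\succ\alpha$ be points of its source. If $k(\beta)$ is algebraic over $k(\rho\beta)$, then $\rho\beta\succ\rho\alpha$.*

*In particular, a dominant generically finite morphism of varieties preserves the relation $\succ$ between fat arcs.*

*Proof.* (a) We may take $K$ algebraically closed. The group $\operatorname{Aut}(K/L)$ acts coefficientwise on $K((t))$, and the orbit of $z$ is finite. Each coefficient therefore has a finite orbit, so it is algebraic over $L$.

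(b) Suppose $\rho\beta=\rho\alpha$. The local ring of $\overline{\{\beta\}}$ at $\alpha$ then lies between $k(\rho\beta)$ and $k(\beta)$, so it is a field. This forces $\alpha=\beta$. ∎

Let $U$ be smooth of dimension $n$, and let $J_mU$ be the scheme of maps $\operatorname{Spec}k[t]/(t^m)\to U$. For an arc $\gamma$ with truncation $\gamma_m\in J_mU$, put
$$d_m(\gamma)=\operatorname{trdeg}_k k(\gamma_m),\qquad \operatorname{codim}\gamma=\lim_{m\to\infty}\bigl(nm-d_m(\gamma)\bigr)\in\mathbb N\cup\{\infty\}.$$
The sequence is nondecreasing, since $J_{m+1}U\to J_mU$ is an $\mathbb A^n$-bundle. If $\beta\succ\alpha$, then $d_m(\beta)>d_m(\alpha)$ for all large $m$. Hence $\operatorname{codim}\beta<\operatorname{codim}\alpha$ when the latter is finite.

The next lemma is a form of the change of variables formula [DL1]. We prove it because we need it for non-birational maps in any characteristic.

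**Lemma 2.2.** *Let $\rho:U\to V$ be a morphism of smooth $n$-folds. If its Jacobian determinant has finite order $e$ along an arc $\gamma$, then $\operatorname{codim}(\rho\gamma)=\operatorname{codim}\gamma+e$.*

*Proof.* Fix $l>e$ and $m\ge l+e$. Let $C\subset J_mU$ be the set of jets of Jacobian order $e$ whose truncation lies in the closure of $\gamma_l$. It is irreducible and locally closed, contains $\gamma_m$, and has dimension $d_l(\gamma)+n(m-l)$. We claim that the nonempty geometric fibers of $C\to J_mV$ have dimension $e$.

Work over an algebraically closed field $K$. Fix a jet on $V$ and an arc $\eta$ extending it. Extend any jet in the fiber to an arc $\xi$. In formal coordinates,
$$\rho(\xi+t^{m-e}z)=\rho(\xi)+t^{m-e}Jz+t^{2(m-e)}H(z),$$
where $J$ is the Jacobian matrix along $\xi$ and $H\in K[z][[t]]^n$. The matrix $t^eJ^{-1}$ is integral and $m>2e$. So Hensel's lemma gives an arc $\xi'\equiv\xi \pmod{t^{m-e}}$ with $\rho\xi'=\eta$.

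Only finitely many arcs $\xi'$ occur, because $\rho$ is étale at their generic points. For each of them, the jets in the fiber that are congruent to $\xi'$ modulo $t^{m-e}$ are parametrized by the kernel of the Jacobian matrix on $(K[t]/t^e)^n$. All these jets lie in $C$, since $m-e\ge l$. By the Smith normal form, the kernel has dimension $e$. This proves the claim.

It follows that
$$d_m(\gamma)-e\le d_m(\rho\gamma)\le d_l(\gamma)+n(m-l)-e.$$
Subtract from $nm$, and let first $m$ and then $l$ tend to infinity. ∎

## 3. Proof of Theorem C

We may assume that $X$ is affine, of dimension $n$. Choose regular functions $x_1,\dots,x_n$ on $X$ with $\omega=dx_1\wedge\dots\wedge dx_n\neq0$. They define a generically étale morphism $x:X\to\mathbb A^n$. In this section $K_Y$ denotes the divisor of $\omega$ on $Y$.

For a fat arc $\gamma$ on $X$, define
$$A(\gamma)=\operatorname{codim}(x\gamma)-\operatorname{ord}_\gamma(K_Y).$$

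**Lemma 3.1.**

(a) *$A(\alpha_E)=A_Y(E)$ for every divisor $E$ over $X$.*

(b) *If $A(\gamma)<\infty$ and $\operatorname{ord}_\gamma$ is nontrivial, then $\operatorname{ord}_\gamma=q\operatorname{ord}_F$ for a divisor $F$ over $X$ and an integer $q\ge1$. Moreover $A(\gamma)\ge qA_Y(F)\ge1$.*

*Proof.* Realize a divisor $F$ as a smooth divisor on a smooth variety $U$ with a birational morphism to $Y$. By the definition of log discrepancy,
$$1+\operatorname{ord}_F(\omega)=A_Y(F)+\operatorname{ord}_F(K_Y).$$
If $\operatorname{ord}_\gamma=q\operatorname{ord}_F$, then $\gamma$ lifts to an arc $\gamma_U$ on $U$ with contact order $q$ along $F$. Lemma 2.2, applied to $U\to\mathbb A^n$, gives
$$A(\gamma)=\operatorname{codim}\gamma_U+q\,(A_Y(F)-1).$$
We have $\operatorname{codim}\gamma_U\ge q$, and for $\gamma=\alpha_F$ both numbers are $1$. This proves (a) and the inequality in (b).

It remains to show that the valuation in (b) is divisorial. The arc $x\gamma$ is fat, has finite codimension, and defines a nontrivial valuation. If its center has codimension at least two, shrink the ambient variety so that the center is smooth, blow up the center, and lift the arc. By Lemma 2.2 the codimension of the arc drops strictly.

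After finitely many steps the center is therefore a divisor. So $\operatorname{ord}_\gamma$ is divisorial on $k(x_1,\dots,x_n)$, and hence on the finite extension $k(X)$. ∎

**Proposition 3.2.** *Let $\alpha$ be a fat arc with $A(\alpha)<\infty$. Let $\beta\succ\alpha$, and suppose no arc lies strictly between them. Then $A(\beta)\le A(\alpha)-1$. If $K_Y$ is ample and equality holds, then $c_Y(\alpha)\subset c_Y(\beta)$.*

*Proof.* **Step 1: a non-archimedean disc.** The local ring $B$ of $\overline{\{\beta\}}$ at $\alpha$ is a domain with exactly two prime ideals. Choose a valuation ring $V$ dominating $B$ and a nonzero element $a\in\mathfrak m_B$. Let $\mathfrak p$ be the smallest prime of $V$ containing $a$, and let $\mathfrak q$ be the largest prime not containing $a$. Then $\mathfrak p\cap B=\mathfrak m_B$ and $\mathfrak q\cap B=0$. So $(V/\mathfrak q)_{\mathfrak p}$ is a rank one valuation ring dominating $B$.

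Let $\Omega$ be the completed algebraic closure of its fraction field, with valuation ring $(R,\mathfrak m)$. The map $\operatorname{Spec}R\to X_\infty$ corresponds to a homomorphism
$$\Phi:\mathcal O(X)\to R[[t]].$$
It represents $\beta$ over $\Omega$, and it represents $\alpha$ modulo $\mathfrak m$.

For $\tau\in\mathfrak m$, the substitution $t\mapsto t+\tau$ is an automorphism of $R[[t]]$. Composing it with $\Phi$ gives a fat arc $\beta_\tau$ with coefficients in $\Omega$, and $\beta_0=\beta$.

By Weierstrass preparation, a series in $R[[t]]$ whose reduction has finite order $d$ has exactly $d$ zeros in $\mathfrak m$, counted with multiplicity. Therefore
$$\sum_{\tau\in\mathfrak m}\operatorname{ord}_{\beta_\tau}(g)=\operatorname{ord}_\alpha(g)\tag{1}$$
for every nonzero $g\in\mathcal O(X)$, and hence for every $g\in k(X)^*$.

**Step 2: positivity.** For a $\mathbb Q$-Cartier divisor $D$ on $Y$, put
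$$\delta(D)=\sum_{\tau\in\mathfrak m}\operatorname{ord}_{\beta_\tau}(D)-\operatorname{ord}_\alpha(D).$$
The sum is finite, because some nonzero function on $X$ vanishes on the image of $\operatorname{Supp}D$. The map $\delta$ is linear, and it vanishes on principal divisors by (1).

If $D$ is ample, some multiple of $D$ is linearly equivalent to an effective divisor not containing $c_Y(\alpha)$. So $\delta(D)\ge0$. If also $c_Y(\alpha)\not\subset c_Y(\beta)$, this effective divisor can be chosen to contain $c_Y(\beta)$, and then $\delta(D)>0$.

Since $K_Y$ is nef, $K_Y+\varepsilon D$ is ample for every ample $D$ and rational $\varepsilon>0$. Hence
$$\delta(K_Y)\ge0.\tag{2}$$

**Step 3: interpolation.** Let $S\subset\mathfrak m$ be a finite set of $r$ elements containing $0$. We claim that
$$\sum_{\tau\in S}\operatorname{codim}(x\beta_\tau)\le\operatorname{codim}(x\alpha)+r-2.\tag{3}$$

Fix $m\geq 1$. Let $L\subset\Omega$ be the field generated over $k$ by $S$ and by the first $m$ coefficients of the series $\Phi(x_i)(t+\tau)$, for all $i$ and all $\tau\in S$. Then
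$$\operatorname{trdeg}_kL\le r-1+\sum_{\tau\in S}d_m(x\beta_\tau).\tag{4}$$

Weierstrass division by $Q=\prod_{\tau\in S}(t-\tau)^m$ gives
$$\Phi(x_i)=P_i+QH_i,\qquad P_i\in R[t],\quad \deg P_i<rm,\quad H_i\in R[[t]].$$
At each $\tau\in S$, the polynomial $P_i$ has the same first $m$ Taylor coefficients as $\Phi(x_i)$. By the Chinese remainder theorem, $P_i\in L[t]$.

On the other hand, $Q$ reduces to $t^{rm}$ modulo $\mathfrak m$. So $P_i$ reduces to the truncation of $\alpha^*x_i$ modulo $t^{rm}$. The residue field of the valued field $L$ therefore has transcendence degree at least $d_{rm}(x\alpha)$.

By Lemma 2.1, $x\beta\succ x\alpha$. So some polynomial over $k$ in the coefficients of the $\Phi(x_i)$ is a nonzero element of $\mathfrak m$. For large $m$ it lies in $L$, and the valuation of $L$ is then nontrivial. A nontrivial valuation has a residue field of strictly smaller transcendence degree, so
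$$\operatorname{trdeg}_kL\ge d_{rm}(x\alpha)+1.\tag{5}$$

Inequalities (4) and (5) give
$$\sum_{\tau\in S}\bigl(nm-d_m(x\beta_\tau)\bigr)\le\bigl(nrm-d_{rm}(x\alpha)\bigr)+r-2.$$
Letting $m\to\infty$ proves (3).

**Step 4: conclusion.** Take $S=\{0\}\cup\{\tau:\operatorname{ord}_{\beta_\tau}(K_Y)\ne0\}$. In terms of $A$, inequality (3) reads
$$A(\beta)+\sum_{\tau\in S\setminus\{0\}}\bigl(A(\beta_\tau)-1\bigr)+\delta(K_Y)\le A(\alpha)-1.$$
All terms are finite. The terms of the sum are nonnegative by Lemma 3.1(b), and $\delta(K_Y)\ge0$ by (2). Thus $A(\beta)\le A(\alpha)-1$.

Equality forces $\delta(K_Y)=0$. If $K_Y$ is ample, Step 2 then gives $c_Y(\alpha)\subset c_Y(\beta)$. ∎

*Proof of Theorem C.* By Lemma 2.1, the nonnegative integer $\operatorname{codim}(x\gamma)$ drops strictly at each step of a chain of generizations of $\alpha_E$. Such chains therefore have bounded length. Choose a longest chain
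$$\beta=\gamma_l\succ\dots\succ\gamma_0=\alpha_E.$$
Proposition 3.2 applies to each step. With Lemma 3.1 it gives $\operatorname{ord}_\beta=q\operatorname{ord}_F$ and
$$qA_Y(F)\le A(\beta)\le A_Y(E)-l.$$
If $qA_Y(F)=A_Y(E)-1$, then $l=1$ and equality holds in Proposition 3.2. This gives the statement about centers. ∎

## 4. A criterion in all dimensions, and surfaces

**Corollary 4.1.** *Let $Y\to X$ be as in Theorem C, and let $E$ be centered in a closed set $Z\subsetneq X$. Then $N_E$ is an irreducible component of $X_\infty^Z$ in each of the following cases:*

1. *$A_Y(E)<A_Y(F)+1$ for every divisor $F$ centered in $Z$. This holds whenever $A_Y(E)<2$.*
2. *$K_Y$ is ample over $X$, $A_Y(E)=2$, and $c_Y(E)\not\subset c_Y(T)$ for every $T$ centered in $Z$ with $A_Y(T)=1$.*

*Proof.* Otherwise there is an arc $\beta\succ\alpha_E$ centered in $Z$. Theorem C gives a divisor $F$ centered in $Z$ with $1\le qA_Y(F)\le A_Y(E)-1$. This contradicts (1). In case (2) it forces $q=A_Y(F)=1$ and equality, so $c_Y(E)\subset c_Y(F)$, again a contradiction. ∎

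*Proof of Theorem B.* Let $f:Y\to X$ be the minimal resolution. Then $K_Y$ is nef over $X$. The center on $Y$ of an essential divisor $E$ is an irreducible component of $f^{-1}(\operatorname{Sing}X)$. If this center is a curve, then $A_Y(E)=1$, and $E$ is Nash by Corollary 4.1(1). This settles normal surfaces.

If $X$ is not normal, the center may be an isolated point $y$ of $f^{-1}(\operatorname{Sing}X)$. Blowing up $y$ gives another resolution, so $E$ is the exceptional curve of that blow-up.

Contracting the $f$-exceptional $(-2)$-curves gives the canonical model $W$ of $X$ [Ar], and $Y\to W$ is an isomorphism near $y$. Hence $A_W(E)=2$. A divisor $T$ centered in $\operatorname{Sing}X$ with $y\in c_W(T)$ has center exactly the smooth point $y$, so $A_W(T)\ge2$. Corollary 4.1(2), applied to $W$, shows that $E$ is Nash. ∎

## 5. Arcs on terminal threefolds

From now on $k=\mathbb C$. The converse direction of Theorem A requires us to produce generizations.

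**Proposition 5.1.** *Let $p$ be a singular point of a terminal threefold $Y$, and let $E$ be a divisor with center $p$.*

(a) *If $\alpha_E$ is maximal in $Y_\infty^p$, then $A_Y(E)\le2$.*

(b) *If $A_Y(E)$ is an integer and $D$ is an effective $\mathbb Q$-Cartier divisor through $p$, then $\alpha_E$ is not maximal in $Y_\infty^{\operatorname{Supp}D}$.*

### Counting equations

For $G\in\mathbb C[y_1,\dots,y_4][[t]]$ and $g_1,\dots,g_c\in\mathbb C[y_1,\dots,y_4]$, let $\mathcal L(G;g_1,\dots,g_c)\subset\mathbb A^4_\infty$ be the closed subscheme defined by
$$G(y(t),t)=0,\qquad g_1(y(0))=\dots=g_c(y(0))=0.$$

**Lemma 5.2.** *Let $\gamma$ be a maximal point of $\mathcal L=\mathcal L(G;g_1,\dots,g_c)$. Suppose that $e=\min_i\operatorname{ord}_tG_{y_i}(\gamma(t),t)$ is finite. Then $d_m(\gamma)\ge3m-e-c$ for all $m>e$.*

*Proof.* Let $\mathcal L_M\subset J_M\mathbb A^4$ be defined by the $M+c$ equations $G\equiv0\pmod {t^M}$ and $g_j(y(0))=0$. The local ring $\mathcal O_{\mathcal L,\gamma}$ is the direct limit of the rings $\mathcal O_{\mathcal L_M,\gamma_M}$. Since $\gamma$ is maximal, every element of its maximal ideal is nilpotent.

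The prime ideal of $\gamma_m$ is finitely generated, so it is already nilpotent in $\mathcal O_{\mathcal L_M,\gamma_M}$ for some $M\ge m+e$. Hence an irreducible component $C$ of $\mathcal L_M$ through $\gamma_M$ maps into the closure of $\gamma_m$, and dominates it. By Krull's theorem, $\dim C\ge3M-c$.

Since $m>e$, we have
$$G(\gamma+t^mz,t)=t^{m+e}H(z,t),$$
where $H(z,0)$ is a nonzero linear form. After extending scalars, the fiber of $\mathcal L_M$ over $\gamma_m$ consists of the $z$ modulo $t^{M-m}$ with $H(z,t)\equiv0\pmod{t^{M-m-e}}$. These equations can be solved successively, so the fiber has dimension $3(M-m)+e$. Thus
$$3M-c\le d_m(\gamma)+3(M-m)+e.\qquad∎$$

### The index one cover

Let $r$ be the index of $K_Y$ at $p$. Shrink $Y$ to an affine neighborhood of $p$ on which $rK_Y\sim0$, and let $\tilde Y\to Y$ be the index one cover. It is Galois with group $\mu_r$ and has a single point $\tilde p$ over $p$. The sheaf $\omega_{\tilde Y}$ has a generator $\sigma$ such that $\sigma^r$ generates $\mathcal O_Y(rK_Y)$.

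We use the following part of the classification of terminal singularities [Mo; Rd, §6].

> There are semi-invariant functions $x_1,\dots,x_4$ on $\tilde Y$ and a semi-invariant series $\phi$ with $\hat{\mathcal O}_{\tilde Y,\tilde p}=\mathbb C[[x_1,\dots,x_4]]/(\phi)$. The weights of $(x_1,x_2,x_3,x_4;\phi)$ are either $\frac1r(a,-a,1,0;0)$ with $\gcd(a,r)=1$, or $\frac14(1,1,3,2;2)$. If $\tilde Y$ is smooth at $\tilde p$, the first case holds with $\phi=x_4$.

The classification supplies analytic coordinates. We replace them by regular semi-invariant functions with the same linear parts, which does not change the weights.

Realize $E$ as $\{u_1=0\}$ on a smooth model with étale coordinates $u_1,u_2,u_3$. Let $K$ be an algebraic closure of the residue field of the generic arc through $E$. That arc embeds $\mathbb C(Y)$ in $K((t))$. The coefficients of the series $u_j(t)$, other than the zero constant term of $u_1(t)$, form a transcendence basis of $K$ over $\mathbb C$.

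The field $\mathbb C(\tilde Y)$ is generated over $\mathbb C(Y)$ by $h=\sigma/(du_1\wedge du_2\wedge du_3)$. The power $h^r$ lies in $\mathbb C(Y)$ and has order $r(A_Y(E)-1)$. So the embedding extends to
$$\mathbb C(\tilde Y)\subset K((t^{1/r})),\qquad \operatorname{ord}_th=A_Y(E)-1.\tag{6}$$
If $A_Y(E)$ is an integer, the image lies in $K((t))$. In all cases we get a local homomorphism $\hat{\mathcal O}_{\tilde Y,\tilde p}\to K[[t^{1/r}]]$.

**Lemma 5.3.** *Let $x_1,\dots,x_4$ be any generators of the maximal ideal of $\mathcal O_{\tilde Y,\tilde p}$, with formal equation $\phi$. Suppose there are rational numbers $w_i,b\geq 0$ such that*
$$\phi(t^{w_1}y_1,\dots,t^{w_4}y_4)=t^bG(y,t)\quad\text{with }G\in\mathbb C[y][[t]],$$
*and such that $x_i=t^{w_i}y_i(t)$ under (6), with $y_i(t)\in K[[t]]$. If $\gamma=(y_1(t),\dots,y_4(t))$ is a maximal point of $\mathcal L(G;g_1,\dots,g_c)$, then*
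$$A_Y(E)\le |w|-b+c,\qquad\text{where }|w|=\textstyle\sum_i w_i.$$

*Proof.* Let each $\partial\in\operatorname{Der}_{\mathbb C}(K)$ act coefficientwise on $K((t^{1/r}))$. Let $\Lambda\subset K[[t]]^4$ be the set of all vectors $\partial\gamma$. In characteristic zero, transcendence degree is the rank of the corresponding differentials. Hence
$$d_m(\gamma)=\dim_K(\Lambda\bmod t^m).$$

As $\partial$ varies, $(\partial u_1,\partial u_2,\partial u_3)$ runs over $tK[[t]]\oplus K[[t]]^2$. By the chain rule, $\Lambda$ is the image of $K[[t]]^3$ under the $4\times3$ matrix with $i$-th row
$$t^{-w_i}\Bigl(t\frac{\partial x_i}{\partial u_1},\ \frac{\partial x_i}{\partial u_2},\ \frac{\partial x_i}{\partial u_3}\Bigr).$$
In particular its entries lie in $K[[t]]$. It has rank three, because the $x_i$ contain a transcendence basis of $\mathbb C(\tilde Y)$. By the Smith normal form, $d_m(\gamma)=3m-\lambda$ for large $m$, where $\lambda$ is the least order of a $3\times3$ minor.

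By the residue formula, $\bigwedge_{j\ne i}dx_j$ is a unit multiple of $\phi_{x_i}\sigma$. Along our arc, $\phi_{x_i}=t^{b-w_i}G_{y_i}$. By (6), the minor omitting row $i$ therefore has order
$$1-\sum_{j\ne i}w_j+(A_Y(E)-1)+(b-w_i)+\operatorname{ord}_tG_{y_i}(\gamma(t),t).$$
So the number $e$ of Lemma 5.2 is finite, and $\lambda=A_Y(E)-|w|+b+e$. That lemma gives $\lambda\le e+c$. ∎

### Proof of Proposition 5.1(a)

Use the semi-invariant coordinates of the classification. The automorphism $t^{1/r}\mapsto \exp(2\pi \mathrm i/r)\,t^{1/r}$ induces through (6) an element $\epsilon\in\mu_r$. Define $w_i\in(0,1]$ by $\epsilon x_i=\exp(2\pi \mathrm i w_i)\,x_i$.

Each $x_i$ has positive order, so $x_i=t^{w_i}y_i(t)$ with $y_i(t)\in K[[t]]$. Let $b>0$ be the least $w$-weight of a monomial of $\phi$. All monomials of $\phi$ have weight congruent to $b$ modulo $\mathbb Z$. So $G=t^{-b}\phi(t^{w_1}y_1,\dots,t^{w_4}y_4)$ lies in $\mathbb C[y][[t]]$.

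Substituting $x_i=t^{w_i}y_i$ in invariant functions defines a morphism $\rho:\mathcal L(G)\to Y_\infty^p$ that sends $\gamma=(y_i(t))$ to $\alpha_E$. Since $x_i^r\in\mathcal O(Y)$, Lemma 2.1(a) shows that $\rho$ induces algebraic extensions of residue fields. By Lemma 2.1(b), $\gamma$ is maximal in $\mathcal L(G)$. Lemma 5.3 gives
$$A_Y(E)\le|w|-b.$$
There are four cases.

* **$\epsilon\ne1$, first type.** Here $w_1+w_2=1$, $w_3<1$, $w_4=1$, and $b$ is a positive integer. So $|w|-b<2$.
* **$\epsilon\ne1$, second type.** Here $w$ is $\frac14(1,1,3,2)$, $\frac14(2,2,2,4)$ or $\frac14(3,3,1,2)$. Correspondingly $b\ge\frac12$, $b\ge1$ or $b\ge\frac12$. So $|w|-b\le\frac74$.
* **$\epsilon=1$ and $\tilde p$ is singular.** Here $|w|=4$ and $b\ge2$. So $|w|-b\le2$.
* **$\epsilon=1$ and $\tilde p$ is smooth.** We show that this case cannot occur.

In the last case $r>1$, $\hat{\mathcal O}_{Y,p}=\mathbb C[[x_1,x_2,x_3]]^{\mu_r}$, and $x_i=ty_i(t)$. Let $v_1,v_2,v_3\in(0,1)$ be the weights of a generator of $\mu_r$. The substitution
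$$x_i=t^{v_i}(t-s)^{1-v_i}y_i(t)$$
sends invariant series into $K[s][[t]]$. It defines a family of arcs centered at $p$ whose member at $s=0$ is $\alpha_E$. The function $x_1^r$ has smaller order along the generic member than along $\alpha_E$. This contradicts maximality. ∎

### Proof of Proposition 5.1(b)

Since $A_Y(E)$ is an integer, (6) lifts $\alpha_E$ to a fat arc $\gamma$ on $\tilde Y$.

The embedding dimension of $\tilde Y$ at $\tilde p$ is at most four. A general projection therefore identifies a Zariski neighborhood of $\tilde p$ with a neighborhood of the origin in a hypersurface $\{\phi=0\}\subset\mathbb A^4$, where now $\phi$ is a polynomial. Near the origin, the preimage of $\operatorname{Supp}D$ is the zero set of one polynomial $g$.

Suppose that $\alpha_E$ is maximal in $Y_\infty^{\operatorname{Supp}D}$. By Lemma 2.1, $\gamma$ is then maximal in $\mathcal L(\phi;g)$. Lemma 5.3 with $w=0$, $b=0$ and $c=1$ gives $A_Y(E)\le1$. This is impossible, because $Y$ is terminal. ∎

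## 6. Proof of Theorem A

Conditions (1) and (2) are sufficient by Corollary 4.1. For the converse, let $E$ be Nash. We may assume that $X$ is affine.

Let $Y\to W$ be any projective crepant birational morphism with $Y$ terminal, so that $A_Y=A_W$. Such morphisms exist [KM, Theorem 6.23]. Let $Z\subset Y$ be the preimage of $\operatorname{Sing}X$. By Lemma 2.1, $\alpha_E$ is maximal in $Y_\infty^Z$.

**Claim.** *We have $A_Y(E)\le2$. If $A_Y(E)=2$, then no effective $\mathbb Q$-Cartier divisor supported in $Z$ contains $c_Y(E)$.*

If $c_Y(E)$ is a singular point, this follows from Proposition 5.1. Otherwise $c_Y(E)$ meets the smooth locus, because terminal threefold singularities are isolated.

In that case, let $C$ be an irreducible component of $Z$ containing $c_Y(E)$. The arcs on the smooth locus of $Y$ centered in $C$ form an irreducible set. By maximality, $\alpha_E$ is its generic point. So $c_Y(E)=C$, and Lemma 2.2 gives $A_Y(E)=\operatorname{codim}_YC$.

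If $C$ were a point, it would be isolated in its fiber over $X$. By Zariski's main theorem $Y\to X$ would be an isomorphism there, although it maps a smooth point to a singular one. Hence $A_Y(E)\le2$. If equality holds, the curve $C$ is a component of $Z$, so it lies in no divisor supported in $Z$. This proves the claim.

It remains to exclude the following situation: $A_W(E)=2$ and $c_W(E)\subset c_W(T)$, where $T$ is centered in $\operatorname{Sing}X$ and $A_W(T)=1$. We do this by choosing $Y$ to suit $T$.

By [BCHM, Corollary 1.4.3], there is a projective birational morphism $W_1\to W$ such that $W_1$ is $\mathbb Q$-factorial, $T$ is a divisor on $W_1$, and no other divisor is exceptional. This morphism is crepant.

Choose a nonzero function $g\in\mathcal O(X)$ vanishing on $\operatorname{Sing}X$, and put $\Delta=\varepsilon(\operatorname{div}g-T)$ on $W_1$. For small rational $\varepsilon>0$, the pair $(W_1,\Delta)$ is klt and $K_{W_1}+\Delta\equiv-\varepsilon T$ over $W$.

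Run the minimal model program for this pair over $W$. The divisor $T$ is positive on each contracted ray, so it is never contracted. We obtain a $\mathbb Q$-factorial crepant model $W_2\to W$ on which $-T$ is nef over $W$.

By the negativity lemma [KM, Lemma 3.39(2)], each fiber of $W_2\to W$ is either contained in $T$ or disjoint from $T$. So $T$ is the full preimage of $c_W(T)$.

Now let $Y\to W_2$ be a projective crepant birational morphism with $Y$ terminal, and let $D$ be the pullback of $T$. Then $D$ is effective and $\mathbb Q$-Cartier, and its support is the preimage of $c_W(T)$. Hence
$$c_Y(E)\subset\operatorname{Supp}D\subset Z.$$
This contradicts the claim. ∎

**Remark.** The proof applies unchanged with $\operatorname{Sing}X$ replaced by any closed subset $\Sigma$ of it, for instance a single singular point. It then determines which sets $N_E$ are irreducible components of $X_\infty^\Sigma$.

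## 7. The revised Nash problem

We use the algebraic formulation of [Ko1]. A *sideways deformation* of a complex arc on $Y$ is an extension $\Phi:\operatorname{Spec}\mathbb C[[s,t]]\to Y$ such that $\Phi^{-1}(\operatorname{Sing}Y)$ is supported at the closed point. The variety $Y$ is *arc-wise Nash-trivial* if a general arc in each component of $Y_\infty^{\operatorname{Sing}Y}$ has a sideways deformation.

A divisor over $X$ is *very essential* if the following holds for every proper birational morphism $Y\to X$ with $Y$ $\mathbb Q$-factorial and arc-wise Nash-trivial: its center on $Y$ is an irreducible component of the preimage of $\operatorname{Sing}X$. The revised Nash problem asks whether every very essential divisor over a normal threefold is Nash.

**Lemma 7.1.** *If $Y$ is $\mathbb Q$-factorial and arc-wise Nash-trivial, then $A_Y(F)\ge2$ for every exceptional divisor $F$ over $Y$.*

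*Proof.* Let $Y'\to Y$ be the canonical model. Suppose that some $F$ centered in $\operatorname{Sing}Y$ has $A_{Y'}(F)<2$. By Corollary 4.1, $F$ is Nash. Shrink $Y$ to an affine open set meeting the center of $F$, and choose a nonzero function $g$ vanishing on that center. There is a nonempty basic open subset of $N_F$ whose complex arcs have sideways deformations.

All these data are defined over a countable algebraically closed field $k_0\subset\mathbb C$. Form the arc $\alpha_F$ over $k_0$. Its residue field is countable, so it embeds in $\mathbb C$ over $k_0$. This gives a complex arc in the chosen open set that represents $\alpha_F$ over $k_0$. Let $\Phi$ be a sideways deformation of it.

The series $\Phi^*g$ has a Puiseux root $t=\tau(s)$ with $\tau(0)=0$. The generic member of the family $\Phi(s,t+\tau(s))$ is centered in $\{g=0\}$ but not in $\operatorname{Sing}Y$. It is therefore a proper generization of $\alpha_F$ over $k_0$. Theorem C gives $A_{Y'}(F)\ge2$, a contradiction.

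So no such $F$ exists. In particular $Y'\to Y$ is small, hence an isomorphism because $Y$ is $\mathbb Q$-factorial. This proves the lemma for divisors centered in $\operatorname{Sing}Y$. Over the smooth locus it is clear. ∎

*Proof of Theorem D.* Let
$$\tilde X=\{u^2(x^2+y^2+z^2)+x^4+y^4+z^4+u^7=0\}\subset\mathbb A^4,$$
and let $\iota(x,y,z,u)=(-x,-y,-z,u)$. We take $X$ to be a small affine neighborhood of the origin in $\tilde X/\iota$.

**The canonical model.** Let $\tilde W\to\tilde X$ be the blow-up of the origin. Its exceptional divisor $\tilde T$ is the quartic surface
$$u^2(x^2+y^2+z^2)+x^4+y^4+z^4=0,$$
whose only singular point is $\tilde p=(0:0:0:1)$. So $\tilde W$ is smooth along $\tilde T\setminus\{\tilde p\}$. At $\tilde p$ it has equation
$$x^2+y^2+z^2+x^4+y^4+z^4+u^3=0.$$
This singularity is isolated, so $\tilde X$ and $X$ have isolated normal singularities at the origin. By adjunction, $K_{\tilde W}\sim-\tilde T$ is relatively ample.

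The fixed locus of $\iota$ on $\tilde W$ consists of $\tilde p$ and the smooth curve $\tilde T\cap\{u=0\}$. The singularities of $W=\tilde W/\iota$ are therefore a curve of $A_1$ points and one point $p$ of analytic type
$$\{x^2+y^2+z^2+u^3=0\}\big/\tfrac12(1,1,1,0).$$
This is a terminal point of type $cA/2$ [Mo]. It is $\mathbb Q$-factorial, because its double cover is factorial [JK, §2]. The weights $\frac12(1,1,1,2)$ define a divisor over $p$ of log discrepancy $\frac32$.

Since $\tilde W\to W$ is étale in codimension one, $K_W$ is ample over $X$. So $W$ is the canonical model of $X$.

**A divisor that is not Nash.** Blowing up $\tilde p$ gives an exceptional quadric cone of log discrepancy $2$, on which $\iota$ acts nontrivially. Its quotient is a divisor $E$ with $A_W(E)=2$ and center $p$. The point $p$ lies on the exceptional divisor $T=\tilde T/\iota$, and $A_W(T)=1$. By Theorem A, $E$ is not Nash.

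**The divisor $E$ is very essential.** Let $Y\to X$ be proper and birational, with $Y$ $\mathbb Q$-factorial and arc-wise Nash-trivial. It suffices to show that $E$ is a divisor on $Y$. Suppose it is not.

Take a common resolution $a:V\to Y$, $b:V\to W$ on which $E$ appears, and put
$$G=a^*K_Y-b^*K_W=\sum_F\bigl(A_W(F)-A_Y(F)\bigr)F.$$
Then $a_*G\ge0$, and $-G$ is $a$-nef. By [KM, Lemma 3.39], $G$ is effective and its support is a union of fibers of $a$. Lemma 7.1 gives $A_Y(E)\ge2=A_W(E)$, so $E\not\subset\operatorname{Supp}G$.

Let $U=Y\setminus a(\operatorname{Supp}G)$. The divisor $b^*K_W$ is numerically trivial on the fibers of $a$ over $U$. Since $K_W$ is ample over $X$, the morphism $b$ contracts these fibers. So $b$ induces a crepant birational morphism $U\to W$, whose image contains $p=b(E)$.

Over a neighborhood of $p$ this morphism contracts no divisor, because $W$ is terminal there. Its exceptional set has pure codimension one there, because $W$ is $\mathbb Q$-factorial at $p$. It is therefore a local isomorphism at any point over $p$.

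Thus $Y$ has a point isomorphic to $(W,p)$, and hence an exceptional divisor of log discrepancy $\frac32$. This contradicts Lemma 7.1. ∎
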